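\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Partitions of the ball and coverings by caps]{Partitions of the ball into few parts and coverings of the sphere by equal caps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a ball of diameter $1$ in $\E^n$ is split into $n+1$ parts, then one of the parts has diameter at least $1-O(1/n)$. This order is sharp. It removes the logarithm from a bound of D.~G.~Larman and N.~K.~Tamvakis, as asked by G.~Kalai, and it remains valid for all bodies of constant width and for $O(n)$ parts. We also prove that every covering of $\S^{n-1}$ by equal caps smaller than a hemisphere has density at least $cn$, with an absolute constant $c>0$. This extends the linear lower bound of H.~S.~M.~Coxeter, L.~Few and C.~A.~Rogers to caps of all radii.
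\end{abstract}

\maketitle

\section{Introduction}

We write $\S^{n-1}$ for the unit sphere of the Euclidean space $\E^n$, $\sigma$ for the uniform probability measure on it, and $\omega_n$ for the volume of the unit ball. Throughout, $n\ge2$. The geodesic distance on $\S^{n-1}$ is denoted by $\theta$, and diameters taken with respect to $\theta$ are called angular. The closed cap with center $v$ and angular radius $\phi$ is $C(v,\phi)$, and its measure is $\Omega(\phi)$.

By the theorem of K.~Borsuk~\cite{Bo}, a ball in $\E^n$ cannot be covered by $n$ sets of smaller diameter, while $n+1$ sets suffice. Let $u(n)$ be the infimum of those $t$ for which a ball of diameter $1$ can be covered by $n+1$ sets of diameter at most $t$. The study of $u(n)$ goes back to H.~Hadwiger~\cite{Ha}. The partition given by a regular simplex shows that $1-u(n)\ge c/n$. In the other direction, D.~G.~Larman and N.~K.~Tamvakis~\cite{LT} used a volume argument to prove
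$$
1-u(n)\le \frac{3\log n}{2n}+O\Big(\frac1n\Big).
$$
G.~Kalai~\cite[Sect.~4.4]{K} asked to determine the behavior of $u(n)$ and, in particular, to close this logarithmic gap. Our first result closes it.

\begin{theorem}\label{thm:ball}
Let $\varepsilon_n:=\big(\omega_n/(n+1)\big)^{1/(n-1)}$. Then
$$
\cos\frac{\varepsilon_n}{2}\le u(n)\le\sqrt{1-\frac1{2n+2}}.
$$
In particular,
$$
\frac1{4n+4}\le 1-u(n)\le\frac{\pi e/4+o(1)}{n}.
$$
\end{theorem}

Only the lower bound on $u(n)$ is new. It is an equality for $n=2$. The same order holds for every body of constant width, and it changes slowly as more parts are allowed.

\begin{theorem}\label{thm:width}
There is an absolute constant $C$ with the following property. If a convex body of constant width $1$ in $\E^n$ is covered by $N\ge n+1$ sets, then one of them has diameter at least
$$
1-C\,\frac{\log^2(2N/n)}{n}.
$$
For $N=n+1$, one of them has diameter at least $\cos\varepsilon_n=1-(\pi e+o(1))/n$.
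\end{theorem}

The topological argument of Borsuk counts the parts but ignores their size, while the volume argument does the opposite. We use the two together. A covering by small sets produces an odd map with Lipschitz coordinates. Topology forces the image of this map to be large, and the volume of the image is then compared with the integral of the Jacobian. This gives the following statement, from which the lower bounds in both theorems follow.

\begin{lemma}\label{lemma:odd}
Suppose that $\S^{n-1}$ is covered by $N\ge n+1$ sets of angular diameter at most $\pi-\varepsilon$, where $0<\varepsilon<\pi$.
\begin{itemize}
\item[(i)] If $N=n+1$, then $\varepsilon\le\varepsilon_n$.
\item[(ii)] In general, $\varepsilon\le C_0\log(2N/n)/\sqrt n$, where $C_0$ is an absolute constant.
\end{itemize}
\end{lemma}

The Jacobian estimate in part~(i) is the one in A.~S.~Besicovitch's inequality for the cube~\cite{Be}. The coordinatewise change of variables in part~(ii) is in the spirit of B.~Klartag's treatment of the waist of the cube~\cite{Kl}. The passage from the sphere to bodies of constant width by means of normals is classical, see H.~Lenz~\cite{Le}.

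We now turn to coverings by equal caps. The density of a covering of $\S^{n-1}$ by $N$ caps of radius $\phi$ is $N\Omega(\phi)$. K.~B\"or\"oczky and G.~Wintsche~\cite{BW}, following P.~Erd\H{o}s and C.~A.~Rogers~\cite{ER}, constructed for every $\phi<\pi/2$ a covering in which no point belongs to more than $O(n\log n)$ caps. A variant of this construction is the main tool of A.~Arman, A.~Bondarenko and A.~Prymak~\cite{ABP} in their exponential lower bounds for illuminating bodies of constant width and for covering by balls of the same diameter.

For coverings of $\E^n$ by equal balls, H.~S.~M.~Coxeter, L.~Few and C.~A.~Rogers~\cite{CFR} showed that the density is at least $(e^{-3/2}+o(1))n$. A linear lower bound is expected on the sphere as well, see~\cite{BW}. To our knowledge, it has been established only for caps that are very small or very close to a hemisphere. We prove it for all radii.

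\begin{theorem}\label{thm:caps}
There is an absolute constant $c>0$ such that, for every $0<\phi<\pi/2$, every covering of $\S^{n-1}$ by $N$ caps of radius $\phi$ satisfies
$$
N\,\Omega(\phi)\ge cn.
$$
\end{theorem}

So the density and the multiplicity in~\cite{BW} are optimal up to a factor $O(\log n)$, uniformly in $\phi$. For the ball, this gives a quantitative bound on covering by smaller homothetic copies.

\begin{corollary}\label{cor:balls}
There is an absolute constant $c'>0$ such that, for $0<r<1$, at least $c'n^{3/2}\sqrt{1-r^2}\,r^{1-n}$ balls of radius $r$ are needed to cover the unit ball of $\E^n$.
\end{corollary}

As in~\cite{CFR}, the proof of Theorem~\ref{thm:caps} starts from the Delaunay triangulation. Instead of comparing its simplices with the regular one, we bound the contribution of each vertex by a one-dimensional maximization. For $0<\beta<\pi/2$ put
$$
I:=\int_0^\pi\sin^{n-2}t\,dt,\qquad
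a(\beta):=\frac{\int_0^\beta\cos t\,\sin^{n-1}t\,dt}{\int_0^\beta\sin^{n-1}t\,dt},
$$
$$
F(\beta):=\frac1I\int_0^\beta\frac{\sin(\beta-t)}{\sin\beta}\,\big(\cos t-a(\beta)\big)\sin^{n-2}t\,dt .
$$
For a convex body $P$ with the origin in its interior, let $\|x\|_P:=\min\{s\ge0:x\in sP\}$.

\begin{lemma}\label{lemma:hat}
Let $P$ be the convex hull of $N$ points of $\S^{n-1}$, and suppose that the origin is interior to $P$. Then for every $0<\beta<\pi/2$,
$$
1-a(\beta)\int_{\S^{n-1}}\|x\|_P\,d\sigma(x)\le N F(\beta).
$$
\end{lemma}

Let us say plainly what is not achieved. Our results concern polynomial factors. They do not improve the exponential bounds of~\cite{ABP} or the bounds on Borsuk numbers. We also fall short of proving the conjecture that the simplex partition of the ball is optimal in every dimension: Theorem~\ref{thm:ball} shows only that it gives $1-u(n)$ up to a constant factor. The stronger belief that the ball is the hardest set to split into $n+1$ parts is false, as V.~Voronov~\cite{V} recently showed already in $\E^3$. Finally, we do not know whether the square of the logarithm in Theorem~\ref{thm:width} is necessary.

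\section{Proofs}

We first treat coverings by arbitrary sets and then coverings by caps. The $k$-dimensional Hausdorff measure is denoted by $\cH^k$, so that $\cH^{n-1}(\S^{n-1})=n\omega_n$. We use the following standard facts.

\smallskip
\noindent\emph{Borsuk's theorem.} If $U\subset\E^n$ is open, bounded, symmetric and contains the origin, then every continuous odd map $\partial U\to\R^{n-1}$ has a zero. In particular, every continuous odd map $\S^{n-1}\to\S^{n-1}$ is onto.

\smallskip
\noindent\emph{Area and coarea formulas} \cite[Sect.~3.2]{F}. The $\cH^k$-measure of the image of a $k$-dimensional measurable set under a locally Lipschitz map is at most the integral of the Jacobian over that set. If $E\subset\R^N$ is countably $n$-rectifiable, then $E\cap s\S^{N-1}$ is countably $(n-1)$-rectifiable for almost every $s$, and $\cH^n(E)\ge\int_0^\infty\cH^{n-1}(E\cap s\S^{N-1})\,ds$.

\smallskip
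\noindent\emph{Crofton's formula on the sphere} \cite[3.2.48]{F}. If $E\subset\S^{N-1}$ is countably $(n-1)$-rectifiable, then the mean number of its points in a uniformly random linear subspace of codimension $n-1$ is $2\cH^{n-1}(E)/(n\omega_n)$.

\begin{proof}[Proof of Lemma~\ref{lemma:odd}]
Let $A_1,\dots,A_N$ be the sets, which we may assume to be non-empty. The hypothesis means that $\theta(A_i,-A_i)\ge\varepsilon$. Define
$$
g_i(x):=\tfrac12\Big(\min\{\theta(x,-A_i),\varepsilon\}-\min\{\theta(x,A_i),\varepsilon\}\Big),\qquad x\in\S^{n-1}.
$$
Each $g_i$ is odd and $1$-Lipschitz with respect to $\theta$. It satisfies $|g_i|\le\varepsilon/2$, and $g_i=\varepsilon/2$ on $A_i$. Since both $x$ and $-x$ are covered,
\begin{equation}\label{eq:minmax}
\max_i g_i(x)=\varepsilon/2,\qquad \min_i g_i(x)=-\varepsilon/2\qquad\text{for all }x\in\S^{n-1}.
\end{equation}

\smallskip
(i) By~\eqref{eq:minmax}, the map $g=(g_1,\dots,g_{n+1})$ takes values in
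$$
\Sigma:=\{y\in\R^{n+1}:\ \max_i y_i=\varepsilon/2,\ \min_i y_i=-\varepsilon/2\}.
$$
Project $\Sigma$ orthogonally onto the hyperplane $\sum y_i=0$ and normalize. This is a continuous odd map from $\Sigma$ to the unit sphere of that hyperplane. It is bijective, because for every non-constant vector $z$ there are unique $s>0$ and $b\in\R$ with $sz+b(1,\dots,1)\in\Sigma$. Hence, by Borsuk's theorem, $g$ maps $\S^{n-1}$ onto $\Sigma$.

For an ordered pair $i\ne j$, let $E_{ij}$ be the set of all $x\in\S^{n-1}$ such that
$$
g_i(x)=\varepsilon/2,\qquad g_j(x)=-\varepsilon/2,\qquad |g_k(x)|<\varepsilon/2\quad\text{for }k\ne i,j .
$$
These $n(n+1)$ sets are pairwise disjoint. The map $(g_k)_{k\ne i,j}$ sends $E_{ij}$ onto the cube $(-\varepsilon/2,\varepsilon/2)^{n-1}$. Its Jacobian is at most $1$ by Hadamard's inequality, since the gradient of each $g_k$ has length at most $1$. So $\cH^{n-1}(E_{ij})\ge\varepsilon^{n-1}$. Summing over all pairs gives $n(n+1)\varepsilon^{n-1}\le n\omega_n$, which is $\varepsilon\le\varepsilon_n$.

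\smallskip
(ii) Extend each $g_i$ to $\E^n$ as a positively homogeneous function of degree $1$. The extension is Lipschitz, and almost everywhere $\|\nabla g_i\|^2\le1+\varepsilon^2/4\le4$. By~\eqref{eq:minmax}, $\max_i|g_i(x)|=\varepsilon\|x\|/2$. Put
$$
L:=\int_0^\infty\frac{dy}{(1+y^2)\sqrt{n/N+y^2}},\qquad \lambda:=\frac{2L}{\varepsilon}.
$$
Splitting the integral at $y=1$, we get
\begin{equation}\label{eq:L}
L\le\operatorname{arsinh}\sqrt{N/n}+\tfrac12\le 3\log(2N/n).
\end{equation}
Let $\psi$ be the solution of
$$
\psi'=\lambda(1+\psi^2)\sqrt{n/N+\psi^2},\qquad\psi(0)=0 .
$$
By the choice of $\lambda$, the function $\psi$ is a smooth odd bijection from $(-\varepsilon/2,\varepsilon/2)$ onto $\R$. On the open unit ball $B\subset\E^n$ define $H=(H_1,\dots,H_N)$ by $H_i:=\psi\circ g_i$. This map is odd and locally Lipschitz, and $\|H(x)\|\to\infty$ uniformly as $\|x\|\to1$. We estimate the $\cH^n$-measure of
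$$
E:=H(B)\cap\{y\in\R^N:\|y\|<2\sqrt n\}
$$
from both sides.

Fix $0<s<2\sqrt n$. The set $U:=\{x\in B:\|H(x)\|<s\}$ is open and symmetric, contains the origin, and has its closure inside $B$. Also, $\|H\|=s$ on $\partial U$. Apply Borsuk's theorem to the composition of $H$ with a linear map $\R^N\to\R^{n-1}$. It shows that $E\cap s\S^{N-1}$ meets every linear subspace of codimension $n-1$, and by symmetry it does so in at least two points. By Crofton's formula, $\cH^{n-1}(E\cap s\S^{N-1})\ge n\omega_ns^{n-1}$ for almost every such $s$. Therefore
\begin{equation}\label{eq:lower}
\cH^n(E)\ge\omega_n(2\sqrt n)^n .
\end{equation}

Now let $x$ be a point of differentiability of all the $g_i$ with $\|H(x)\|<2\sqrt n$. The $i$-th row of the matrix $DH(x)$ is $(1+H_i^2)w_i$, where
$$
\|w_i\|^2\le4\lambda^2\big(n/N+H_i^2\big),\qquad\text{so that}\qquad\sum_{i=1}^N\|w_i\|^2\le20\lambda^2n .
$$
Let $W$ be the $N\times n$ matrix with rows $w_i$. By the Cauchy--Binet formula and the inequality between the geometric and arithmetic means,
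$$
\sqrt{\det(DH^TDH)}\le\sqrt{\det(W^TW)}\,\prod_{i=1}^N(1+H_i^2)\le(20\lambda^2)^{n/2}e^{4n}.
$$
Hence $\cH^n(E)\le\omega_n(20\lambda^2)^{n/2}e^{4n}$. Comparing this with~\eqref{eq:lower}, we obtain $\lambda\ge e^{-4}\sqrt{n/5}$. Since $\varepsilon=2L/\lambda$, the claim follows from~\eqref{eq:L}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Suppose that a ball of diameter $1$ is covered by $n+1$ sets of diameter at most $\cos(\varepsilon/2)$, where $0<\varepsilon<\pi$. Their traces on the boundary sphere have angular diameter at most $\pi-\varepsilon$. So $\varepsilon\le\varepsilon_n$ by Lemma~\ref{lemma:odd}(i), and $u(n)\ge\cos(\varepsilon_n/2)$. Stirling's formula gives $\varepsilon_n^2=(2\pi e+o(1))/n$, which yields the stated upper bound on $1-u(n)$.

For completeness, we estimate the simplex partition. Identify $\E^n$ with the hyperplane $\sum x_i=0$ in $\R^{n+1}$, and let the $i$-th part consist of the points of the ball whose $i$-th coordinate is maximal. Take unit vectors $x,y$ with maximal $i$-th coordinate, and let $x_j$ be the smallest coordinate of $x$. The variance of the coordinates of $x$ is $1/(n+1)$, so $x_i-x_j\ge2/\sqrt{n+1}$. As $y_i\ge y_j$, the vector $z=x+y$ satisfies
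$$
\|z\|^2\ge\tfrac12(z_i-z_j)^2\ge\frac2{n+1}.
$$
Thus $\|x-y\|^2=4-\|z\|^2\le4-2/(n+1)$. By convexity, the same bound holds for $\|sx-ty\|^2$ with $s,t\in[0,1]$. Scaling by $1/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $K$ have constant width $1$, and let $X_1,\dots,X_N$ cover $K$ and have diameter at most $D$, where $0<D<1$. For $v\in\S^{n-1}$, let $x(v)$ be the point of $K$ with outer normal $v$. This point is unique, and $x(v)-x(-v)=v$. The sets $A_i:=\{v:x(v)\in X_i\}$ cover $\S^{n-1}$. For $v,w\in A_i$ we have
$$
D\ge\big(x(v)-x(w)\big)\cdot v=\big(x(v)-x(-w)\big)\cdot v-w\cdot v\ge-w\cdot v .
$$
So each $A_i$ has angular diameter at most $\pi-\varepsilon$, where $\cos\varepsilon=D$. Since $1-D\le\varepsilon^2/2$, both assertions follow from Lemma~\ref{lemma:odd}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:hat}]
Write $a=a(\beta)$. The value $F(\beta)$ is positive, as will be seen below, so we may assume that the points $v_1,\dots,v_N$ are distinct. They are then the vertices of $P$. Triangulate $\partial P$ without adding new vertices. Every $x\in\E^n$ has a unique representation
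$$
x=\sum_{i=1}^N\lambda_i(x)v_i,\qquad\lambda_i(x)\ge0,
$$
in which the $v_i$ with $\lambda_i(x)>0$ lie in one simplex of the triangulation. The functions $\lambda_i$ are continuous and positively homogeneous, and $\sum_i\lambda_i(x)=\|x\|_P$. Hence
$$
\sum_{i=1}^N\lambda_i(x)\,(x\cdot v_i-a)=1-a\|x\|_P\qquad\text{for }x\in\S^{n-1}.
$$
It therefore suffices to show that, for each $i$,
\begin{equation}\label{eq:vertex}
\int_{\S^{n-1}}\lambda_i(x)\,(x\cdot v_i-a)\,d\sigma(x)\le F(\beta).
\end{equation}

If $\lambda_i(x)>0$, then by uniqueness of the representation $\lambda_i(x+sv_i)=\lambda_i(x)+s$ for all $s\ge-\lambda_i(x)$. Fix a unit vector $w\perp v_i$. Since $\lambda_i(v_i)=1$, we have $\lambda_i(sv_i+w)>0$ for large $s$. These two facts imply that
$$
\lambda_i(sv_i+w)=\max\{s-\cot\alpha,0\}\qquad\text{for all }s\in\R,
$$
with some $\alpha=\alpha(w)\in(0,\pi)$. By homogeneity, at the point $v_i\cos t+w\sin t$, $0<t<\pi$, the function $\lambda_i$ equals $\cos t-\cot\alpha\sin t$ if $t\le\alpha$, and vanishes otherwise. In polar coordinates around $v_i$, the left-hand side of~\eqref{eq:vertex} is thus the average over $w$ of $G(\alpha(w))/I$, where
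$$
G(\alpha):=\int_0^\alpha(\cos t-\cot\alpha\sin t)(\cos t-a)\sin^{n-2}t\,dt .
$$
Differentiating, we find
$$
G'(\alpha)=\frac1{\sin^2\alpha}\int_0^\alpha(\cos t-a)\sin^{n-1}t\,dt .
$$
The last integrand changes sign once on $(0,\pi)$, from positive to negative, and the integral vanishes at $\alpha=\beta$ by the definition of $a$. So $G$ increases on $(0,\beta)$ and decreases on $(\beta,\pi)$. Its maximum is $G(\beta)=IF(\beta)$, which is positive because $G(0+)=0$. This proves~\eqref{eq:vertex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
The density of a covering is at least $1$, so we may assume that $n\ge200$. Let $P$ be the convex hull of the centers of the caps. The covering property says that the support function of $P$ is at least $\cos\phi$ on $\S^{n-1}$. Hence $P$ contains the ball of radius $\cos\phi$ about the origin. In particular, $N\ge n+1$, and
\begin{equation}\label{eq:gauge}
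\|x\|_P\le1/\cos\phi\qquad\text{for }x\in\S^{n-1}.
\end{equation}

Suppose first that $\cos^2\phi\le100/n$. Then $\Omega(\phi)\ge\sigma\{x:x_1\ge10/\sqrt n\}$. The latter measure is positive for every $n\ge200$ and tends to a positive Gaussian tail probability. So it is bounded below by an absolute constant, and the theorem follows from $N\ge n+1$.

Now let $\cos^2\phi>100/n$. Put $\delta:=\tan^2\phi/n<1/100$, and define $\beta\in(\phi,\pi/2)$ by $\cos\beta=(1-3\delta)\cos\phi$. Then
\begin{equation}\label{eq:beta}
\sin^2\beta\le\sin^2\phi+6\delta\cos^2\phi=\Big(1+\frac6n\Big)\sin^2\phi,\qquad\tan^2\beta\le1.1\,n\delta .
\end{equation}

We need a simple estimate of moments. Let $j\ge2$, let $t$ be a random point of $[0,\beta]$ with density proportional to $\sin^jt$, and put $z:=\cos t-\cos\beta$. The density of $z$ on $[0,1-\cos\beta]$ is proportional to $\big(1-(\cos\beta+z)^2\big)^{(j-1)/2}$. Its logarithmic derivative is at most $-\kappa_j$, where
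$$
\kappa_j:=\frac{(j-1)\cos\beta}{\sin^2\beta}.
$$
So $z$ is stochastically dominated by an exponential random variable with rate $\kappa_j$. Consequently, the mean of $z$ is at most $1/\kappa_j$, and the mean of $z^2$ is at most $2/\kappa_j^2$.

Taking $j=n-1$ and using~\eqref{eq:beta}, we get
$$
a(\beta)\le\Big(1+\frac{\tan^2\beta}{n-2}\Big)\cos\beta\le(1+2\delta)(1-3\delta)\cos\phi\le(1-\delta)\cos\phi .
$$
Together with~\eqref{eq:gauge} and Lemma~\ref{lemma:hat}, this gives
\begin{equation}\label{eq:main}
\delta\le NF(\beta).
\end{equation}

To bound $F(\beta)$, note that $\cos t-a(\beta)\le z$, because $a(\beta)\ge\cos\beta$. Also, for $0\le t\le\beta$,
$$
0\le\sin(\beta-t)\le2\sin\frac{\beta-t}2=\frac{z}{\sin\frac{\beta+t}2}\le\frac{2z}{\sin\beta}.
$$
The moment estimate with $j=n-2$ and~\eqref{eq:beta} now yield
\begin{equation}\label{eq:F}
F(\beta)\le\Omega(\beta)\,\frac2{\sin^2\beta}\cdot\frac2{\kappa_{n-2}^2}=\frac{4\tan^2\beta}{(n-3)^2}\,\Omega(\beta)\le\frac{5\delta}n\,\Omega(\beta).
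\end{equation}

It remains to compare $\Omega(\beta)$ with $\Omega(\phi)$. Let $\rho:=\sin\beta/\sin\phi>1$. The substitution $\sin t=\rho s$ gives
$$
I\,\Omega(\beta)=\rho^{n-1}\int_0^{\sin\phi}\frac{s^{n-2}\,ds}{\sqrt{1-\rho^2s^2}} .
$$
The ratio $(1-s^2)/(1-\rho^2s^2)$ increases with $s$ and equals $\cos^2\phi/\cos^2\beta$ at $s=\sin\phi$. Hence, by~\eqref{eq:beta},
$$
\Omega(\beta)\le\rho^{n-1}\,\frac{\cos\phi}{\cos\beta}\,\Omega(\phi)\le\frac{e^3}{0.97}\,\Omega(\phi)\le21\,\Omega(\phi).
$$
Combining this with~\eqref{eq:main} and~\eqref{eq:F}, we conclude that $N\Omega(\phi)\ge n/105$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balls}]
A ball of radius $r<1$ meets $\S^{n-1}$ in a subset of a cap of radius $\phi=\arcsin r$. We have
$$
\Omega(\phi)\le\frac1{I\cos\phi}\int_0^\phi\cos t\,\sin^{n-2}t\,dt=\frac{r^{n-1}}{(n-1)I\sqrt{1-r^2}},
$$
and $I\sqrt n$ is bounded below by a positive absolute constant. The claim follows from Theorem~\ref{thm:caps}.
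\end{proof}

\end{document}
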